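\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lg}{Log}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}

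\begin{document}

\title[The null condition without localization]{Space-time resonances and the null condition\\ for wave systems with non-localized data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and scattering for first order systems of wave equations on $\R\times\R^3$ whose quadratic terms vanish on the space-time resonant set. The data need only be small in $H^s$ for some $s>1/2$, with no decay or angular regularity. Scattering takes place with a loss of derivatives at most proportional to the size of the data. An example shows that some loss is unavoidable and that $s=1/2$ cannot be reached. In particular, quadratic semilinear systems satisfying Klainerman's null condition have global solutions for small data in $H^{3/2+}\times H^{1/2+}$.
\end{abstract}

\maketitle

\section{Introduction}

The global theory of small solutions to quadratic wave equations in three dimensions rests on two kinds of hypotheses. One concerns the structure of the nonlinearity. The other is some localization of the data, from which the decay of solutions is derived. We show that for semilinear systems the second hypothesis can be dropped. We study the system
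\begin{equation}\tag{W}\label{W}
\partial_tu_j-i\iota_j\Lambda u_j=\sum_{k,l=1}^NT_{q_{jkl}}(u_k,u_l),\qquad u_j(0)=u_j^0,\qquad j=1,\dots,N,
\end{equation}
on $\R\times\R^3$, where $\Lambda=|\nabla|$, $\iota_j=\pm1$, and
\[
\widehat{T_q(f,f')}(\xi_0)=\int_{\xi_1+\xi_2=\xi_0}q(\xi_1,\xi_2)\hat f(\xi_1)\hat f'(\xi_2)\,d\xi_1 .
\]
Complex conjugates are allowed for by adding them to the list of unknowns.

Pusateri and Shatah \cite{PS} introduced a non-resonance condition for \eqref{W} which extends the null condition. Under this condition and two technical restrictions on the symbols, they proved global existence, decay at the rate $t^{-1}$, and scattering in $H^2$, provided that
\begin{equation}\label{PSdata}
\|xu^0\|_{H^2}+\|\Lambda x^2u^0\|_{H^1}+\|u^0\|_{H^m}\ll1\quad\text{for some large $m$.}
\end{equation}
Our theorem removes the weights and the two restrictions. It also covers all regularities above the scale invariant space $\dot H^{1/2}$.

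\begin{theo}\label{main}
Let \eqref{W} be non-resonant in the sense of Definition \ref{null}, and let $s>1/2$. There are $\e_0,C>0$ such that, for $\e\le\e_0$, every datum with
\[
\|u^0\|_{H^s}\le\e
\]
gives rise to a global solution $u\in C(\R;H^s)$. If $u^0\in H^m$ for some $m\ge s$, with any size, then $u\in C(\R;H^m)$,
\begin{equation}\label{mainbound}
\|u(t)\|_{H^{m-C\e}}+\jp t^{-C\e}\|u(t)\|_{H^m}\lesssim_m\|u^0\|_{H^m},
\end{equation}
and $u$ scatters in $H^{m-C\e}$ to a linear solution as $t\to\pm\infty$. The map $u^0\mapsto u$ is continuous from the ball of $H^s$ into $C([-t_*,t_*];H^s)$ for every $t_*$, and Lipschitz into $L^\infty(\R;L^2)$.
\end{theo}

For $m>3/2$ the solution is unique in $C(\R;H^m)$. For rougher data, uniqueness means that $u$ is the only limit of smooth solutions. The range $s>1/2$ is optimal, and $C\e$ cannot be replaced by $0$.

\begin{theo}\label{sharp}
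Let $N=3$ and $\iota_j=1$. Let $q_{312}=e_1\cdot(\xi_1/|\xi_1|-\xi_2/|\xi_2|)$, and let all other symbols vanish. This system is non-resonant. For every $s\ge0$ there are arbitrarily small data in $H^s$ for which $\sup_{t\ge0}\|u(t)\|_{H^s}=\infty$. If $s\le1/2$, they can be chosen so that $u\notin L^\infty([0,t_*];H^s)$ for every $t_*>0$.
\end{theo}

Theorem \ref{main} applies in particular under the classical null condition.

\begin{cor}\label{classical}
Consider $\Box\Phi_j=\sum_{k,l}Q_{jkl}(\partial\Phi_k,\partial\Phi_l)$ on $\R^{1+3}$, where the $Q_{jkl}$ are bilinear forms with $Q_{jkl}(X,X)=0$ for all null vectors $X$. If $\partial\Phi(0)=(\partial_t\Phi,\nabla\Phi)(0)$ is small in $H^s$ for some $s>1/2$, then the solution is global, and the conclusions of Theorem \ref{main} hold for $\partial\Phi$.
\end{cor}

We do not claim a rate of pointwise decay. For $H^s$ data there is none even for the linear equation. Quasilinear terms, terms of higher degree and multiple speeds are not treated here.

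\subsection{Background}
Global existence under the null condition was proved by Klainerman \cite{K} and Christodoulou \cite{Ch}, for data in weighted spaces. The proof in \cite{PS} uses the space-time resonance method of Germain, Masmoudi and Shatah \cite{GMS}, which builds on normal forms \cite{Sh}. The localization of the data has since been weakened in several ways. Hidano and Yokoyama \cite{HY} lowered the weights and the regularity needed by the vector field method. Gao and Yin \cite{GY} treated the Chaplygin gas equation, and related systems, with the weight $\jp x^{1+}$. Zhang and Zhou \cite{ZZ} treated a quasilinear equation with null structure, assuming slightly more than two angular derivatives in place of weights. These results include quasilinear equations, but each uses a norm that is not translation invariant.

In translation invariant spaces, Klainerman and Machedon \cite{KM} showed that null forms allow a local theory for $\Phi\in H^{3/2+}$. Tataru \cite{Ta} obtained global solutions in the critical Besov space for wave maps, where only the special null form $Q_0$ occurs. Sterbenz proved global results for general quadratic terms in dimensions six and higher \cite{S1}, and in dimension four with angular regularity \cite{S2}. For cubic quasilinear systems in three dimensions, Gao, Li and Yin \cite{GLY} obtained almost global solutions for unweighted data. To our knowledge, Corollary \ref{classical} was not known for general null forms, however large $s$ is taken.

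The proof borrows from several sources. We use the spaces $U^p,V^p$ of \cite{KoT,HHK}, and the bilinear restriction theorem of Wolff and Tao \cite{Wo,Tao} in the form given by Candy \cite{C}. Bilinear estimates for piecewise free waves without a high frequency loss appear in \cite{C,CH}; Lemma \ref{steps} is an elementary variant. The level set decomposition of Section \ref{secbil} is in the spirit of \cite{MVV,KT}. Our $Z$ norm plays the role of the $L^1L^\infty$ type norms of \cite{KlT,KST}. The Gronwall argument comes from the theory of rough paths \cite{L,D}, with a greedy partition of time as in \cite{CLL}.

\subsection{Notations}
We write $\cL=\partial_t-i\iota\Lambda$ and $\cI F(t)=\int_0^te^{i(t-t')\iota\Lambda}F(t')\,dt'$, and we usually omit component indices. The \emph{profile} of $u$ is $e^{-it\iota\Lambda}u$, and a \emph{free wave} is a function with constant profile. In a component of sign $\iota$, the \emph{direction} of the frequency $\xi$ is $\iota\xi/|\xi|$. It is unchanged by complex conjugation, which reverses both $\iota$ and $\xi$.

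The letters $\la,\mu,\nu,d,D,h$ denote dyadic numbers. A function \emph{has frequency} $\la$ if its Fourier support lies in $\{|\xi|\sim\la\}$. We let $u_\la=P_\la u$ be the homogeneous Littlewood--Paley pieces, $\tilde P_\la$ a fattened projection, and $u_{\ll\la}=P_{\le c_*\la}u$ for a fixed small $c_*$. The modulation projections $Q_d,Q_{<d},Q_{\ge d}$ are Littlewood--Paley projections in time, applied to the profile. Lorentz spaces are denoted by $L^{p_1,p_2}$. Finally,
\[
\Lg x=\log(2+x),\qquad [x:x']=\min(x/x',x'/x).
\]

\section{Resonance analysis and non-resonant bilinear forms}

\subsection{Resonance analysis}
Fix $j,k,l$ and put $\tau_0=\iota_j|\xi_0|$, $\tau_1=\iota_k|\xi_1|$, $\tau_2=\iota_l|\xi_2|$. Then $\xi_n=\tau_n\omega_n$, where $\omega_n$ is the direction of $\xi_n$. The phase in Duhamel's formula for the profile is $\phi=\tau_1+\tau_2-\tau_0$. Its gradient in $\xi_1$, at fixed $\xi_0$, is $\omega_1-\omega_2$. From $\xi_0=\xi_1+\xi_2$ we get
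\begin{equation}\label{identities}
\phi\,(\phi+2\tau_0)=\tau_1\tau_2|\omega_1-\omega_2|^2,\qquad
\tau_0(\omega_0-\omega_2)=\tau_1(\omega_1-\omega_2)+\phi\,\omega_2 .
\end{equation}
Thus the space-time resonant set, on which $\phi$ and its gradient vanish, is
\[
\mathscr R=\{\omega_0=\omega_1=\omega_2\},\quad\text{together with $\{\xi_0=0\}$ when $\iota_k=-\iota_l$.}
\]

\subsection{Non-resonant bilinear forms}
We use the symbol classes of \cite{PS}.

\begin{defin}
The class $\cB_n$ consists of the symbols that are homogeneous of degree $n$, are smooth where $\xi_0,\xi_1,\xi_2\neq0$, and have the following property. Where one of these frequencies, $\xi$, is much smaller than another, $\xi'$, with $|\xi'|\sim1$, the symbol is a smooth function of $(|\xi|,\xi/|\xi|,\xi')$ up to $|\xi|=0$.
\end{defin}

\begin{defin}\label{null}
System \eqref{W} is \emph{non-resonant} if each $q_{jkl}$ belongs to $\cB_0$ and vanishes on the corresponding set $\mathscr R$.
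\end{defin}

Suppose that $f,f'$ have frequencies $\la_1\le\la_2$ and that $\mathfrak m\in\cB_n$. A Fourier series expansion of the symbol writes $\la_2^{-n}T_{\mathfrak m}(f,f')$ as an absolutely convergent sum of terms
\begin{equation}\label{product}
M\big(f(\cdot-x')\,f'(\cdot-x'')\big),\qquad M\text{ a Mikhlin multiplier.}
\end{equation}
Hence $T_{\mathfrak m}$ can be treated as $\la_2^n$ times a product in H\"older's inequality, including in Lorentz spaces. After a projection $P_{\la_0}$, the multiplier $M$ has an integrable kernel.

\subsection{Examples of non-resonant systems}
The symbols considered in \cite{PS} are $a\phi+b\cdot(\omega_1-\omega_2)$ with $a\in\cB_{-1}$ and $b\in\cB_0$. They belong to $\cB_0$ and vanish on $\mathscr R$. The further conditions imposed there on $a$ and $b$ are not needed here.

For the system of Corollary \ref{classical}, set $u_\pm=(\partial_t\pm i\Lambda)\Phi$. Then $(\partial_t\mp i\Lambda)u_\pm=\Box\Phi$, and $\partial\Phi$ is obtained from $u_\pm$ by the multipliers $\frac12(1,\omega)$. The symbols are therefore constant multiples of $Q_{jkl}((1,\omega_1),(1,\omega_2))$. These vanish when $\omega_1=\omega_2$, so the corollary follows from Theorem \ref{main}. The symbol in Theorem \ref{sharp} is of this type.

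\subsection{The interaction near the resonant set}
Let $\chi$ be smooth, equal to $1$ on $[-1/2,1/2]$, and supported in $[-1,1]$. We split
\begin{equation}\label{split}
q=\tilde q+i\phi a,\qquad\tilde q=q\,\chi(\phi/|\xi_0|),\qquad T:=T_{\tilde q}.
\end{equation}
Then $\tilde q\in\cB_0$ and $a\in\cB_{-1}$. This needs checking only near $\xi_0=0$. If $\iota_k=\iota_l$, then $|\phi|\sim|\xi_1|$ there. If $\iota_k=-\iota_l$, then both $\phi/|\xi_0|$ and $q/|\xi_0|$ are smooth in polar coordinates.

Fix frequencies $|\xi_n|\sim\la_n$, and let $\mu$ and $\la$ be the smallest and largest of $\la_0,\la_1,\la_2$. Let $T^d$ be the part of $P_{\la_0}T$ smoothly localized to $d/2\le|\phi|\le2d$. On the support of $\tilde q$ we have $|\phi|\le|\xi_0|$. This forces $d\lesssim\mu$ and $|\phi+2\tau_0|\sim\la_0$. By \eqref{identities},
\begin{equation}\label{angles}
|\omega_1-\omega_2|\sim\beta:=\Big(\frac{d\la_0}{\la_1\la_2}\Big)^{1/2}\sim\frac{\theta\la_0}{\la},\qquad\theta:=(d/\mu)^{1/2}.
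\end{equation}
Moreover, all three directions lie within $O(\theta)$ of each other, and those of the two highest frequencies lie within $O(\theta\mu/\la)$.

For $n=1,2$ let $\ell_n=\min(\la_0,\la_n)$. A \emph{plate} is a set of frequencies $|\xi_n|\sim\la_n$ with direction in a cap of radius a small multiple of $\beta$, and with modulus in an interval of length a small multiple of $\ell_n$. It is comparable to a box with sides $\ell_n,\ell_n\theta,\ell_n\theta$.

\begin{lem}\label{model}
We have $T^d=\sum_\Pi T^d_\Pi$, where $\Pi=(\Pi_1,\Pi_2)$ runs over pairs of plates whose caps are at distance $\sim\beta$. The plates have bounded overlap, and each occurs in $O(1)$ pairs. Furthermore,
\[
T^d_\Pi(f,f')=\beta\sum_{n\in\mathbb Z^6}\jp n^{-10}A_{\Pi,n}f\cdot B_{\Pi,n}f',
\]
where $A_{\Pi,n},B_{\Pi,n}$ are Fourier multipliers supported in $\Pi_1,\Pi_2$, with kernels uniformly bounded in $L^1$. If $\la_1\ll\la_2$, the same holds for $(\la/\mu)[P_\la,T^d(f,\cdot)]f'$.
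\end{lem}

\begin{proof}
Insert smooth partitions of unity subordinate to plates. By \eqref{angles} and $\big||\xi_1|-|\xi_2|\big|\le|\xi_0|$, each plate interacts with $O(1)$ others. Rescale $\Pi_1$ and $\Pi_2$ to unit size, and let $\omega_*$ be the center of the cap of $\Pi_2$. In the new variables, the functions
\[
\frac{|\xi_n|}{\la_n},\qquad\frac{\tau_1+\tau_2}{\la_0},\qquad\frac{\omega_1-\omega_*}\beta,\qquad\frac{\omega_2-\omega_*}\beta,\qquad\frac{\omega_0-\omega_*}\theta
\]
have bounded derivatives of all orders. By \eqref{identities}, so has $\phi/d$.

The same is true of $q/\beta$. Indeed, if $\la_0\sim\la$, then $q$ is a smooth function of $\omega_1$, $\omega_2$ and the ratio of the smaller input modulus to the larger, and it vanishes for $\omega_1=\omega_2$. If $\la_0\ll\la$, then $\iota_k=-\iota_l$. In that case $q$ is $|\xi_0|/|\xi_1|$ times a smooth function of $(|\xi_0|/|\xi_1|,\omega_0,\omega_1)$ that vanishes for $\omega_0=\omega_1$.

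It remains to expand the symbol in Fourier series. For the commutator, the symbol has an additional factor that is $O(\mu/\la)$ together with its rescaled derivatives.
\end{proof}

All our bounds will be uniform in $n$, so we suppress this index.

\section{Outline of the proof}

Two difficulties shape the argument.

$a)$ Let a wave of frequency $1$ act on a wave of frequency $\la$. Every dyadic angle between $1/\la$ and $1$ contributes equally, and the resulting operator can have norm of order $\sqrt{\log\la}$; see Section \ref{secsharp}. This rules out a contraction in $L^\infty H^s$. Instead we divide time into intervals on which this interaction is small. Each interval costs a constant factor, so we can afford $O(\e\log\la)$ of them, but not an extra factor $\log\log\la$. Such a factor arises naturally from the failure of the $L^2L^\infty$ Strichartz estimate \cite{MS}. We avoid it by measuring only the first two iterated integrals of the operator. Their main terms are boundary terms, for which there is a Bessel inequality without logarithmic loss.

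$b)$ The low frequency wave is not free, and its high modulation part can resonate with a wave of much higher frequency. Energy norms control this only with a loss of half a derivative. We therefore measure it along free waves, by a norm $Z$ that is estimated from the equation.

\subsection{Splitting of the solution}
We may symmetrize the symbols, so that $T_q$, $T$ and $T_a$ are symmetric bilinear maps on $\mathbb C^N$-valued functions. Set
\[
g=T_a(u,u),\qquad w=u-g .
\]
Since $\cL g=T_{i\phi a}(u,u)+2T_a(\cL u,u)$, we obtain
\begin{equation}\label{eqw}
\cL w=T(w,w)+2T(g,w)+T(g,g)-2T_a(T_q(u,u),u).
\end{equation}
We work with smooth solutions on $[0,t_*]$. Outside this interval we extend $w$ as a free wave and $g$ by zero, and we cut off all source terms.

\subsection{Function spaces}
A $U^p$ atom is a function $\sum_n1_{J_n}(t)e^{it\iota\Lambda}f_n$, with finitely many disjoint intervals $J_n$ and $\sum\|f_n\|_2^p\le1$. The space $U^p$ is the corresponding atomic space. The $V^p$ norm is the sum of the $L^\infty L^2$ norm and the $p$-variation of the profile.

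We use the following facts \cite{KoT,HHK}, for right-continuous functions. One has $U^p\subset V^p\subset U^{p_1}$ for $p<p_1$. The operators $Q_{<d}$ and $1_J(t)$ are uniformly bounded on these spaces, and
\begin{equation}\label{modul}
\|Q_{\ge d}u\|_{L^pL^2}\lesssim d^{-1/p}\|u\|_{V^p}.
\end{equation}
The norm $\|\cI F\|_{V^{3/2}}$ is controlled by the pairings $\int\jp{F,\psi}\,dt$ with $U^3$ atoms $\psi$, and in particular by $\|F\|_{L^1L^2}$. If $p\le2$, Minkowski's inequality on atoms gives, for Fourier multipliers $A_n$,
\begin{equation}\label{ortho}
\sum_n\|A_nu\|_{U^p}^2\le\sup_\xi\Big(\sum_n|A_n(\xi)|^2\Big)\|u\|_{U^p}^2 .
\end{equation}

We now fix the parameters. Let $\sigma=\min(\frac1{10},\frac12(s-\frac12))$ and $s_0=\frac12+\sigma$. Choose $\frac32<p_0<p<2<r<3$ so close to $2$ that the numbers $\vartheta$ and $\delta$ defined by
\[
\frac1{p_0}=\frac{2\vartheta}3+\frac{1-\vartheta}r,\qquad\frac1\varrho=\frac1p+\frac12,\qquad\delta=1-\varrho
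\]
are at most $\sigma/16$. Put $\eta=\delta^2/16$ and $\gamma=\frac12-\frac\delta4$. Implicit constants may depend on these parameters.

For functions of frequency $\la$ we set
\[
\|g\|_{\cG}=\|g\|_{L^\infty L^2}+\la^{1/2}\|g\|_{L^2L^2},\qquad Y=U^p+\cG .
\]
For $m\ge0$, the solution $u=w+g$ is measured by
\[
\|u\|_m=\|P_{\le1}w\|_{U^p}+\sup_{\la>1}\la^m\|w_\la\|_{U^p}+\sup_\la\jp\la^m\|g_\la\|_\cG .
\]

A \emph{test wave} is a scalar free wave $v$ of either sign, at a single dyadic frequency, with $\|v(0)\|_2\le1$. Let $b$ have frequency $\mu$, let $d\le C_0\mu$ with $C_0$ a large fixed constant, and put $\theta=(d/\mu)^{1/2}$. Let $(P_\kappa)$ be a smooth partition of directions into caps of radius $\sim\theta$. Define
\[
z_d(b;K,\la)=\theta\,\sup\sum_{j=1}^K\int_{I_j}\int_{\R^3}|Q_dP_{\kappa_j}b|\,|v_j|^2\,dx\,dt .
\]
The supremum is over disjoint intervals $I_j$, caps $\kappa_j$, and test waves $v_j$ of frequency at most $\la$. We set
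\begin{equation}\label{Znorm}
\|b\|_Z=\sup_{K\ge1,\ \la\ge\mu}K^{-\eta}\Big(\|z_d(b;K,\la)\|_{\ell^2_d}+(\Lg\tfrac\la\mu)^{-1/2}\|z_d(b;K,\la)\|_{\ell^1_d}\Big).
\end{equation}
This seminorm vanishes on free waves and scales like $\mu^{1/2}\|b\|_{U^p}$.

\subsection{Strategy of the proof and organization of the paper}
The bootstrap assumption is
\begin{equation}\label{boot}
\|u\|_{s_0}+\sup_\mu\,[\mu:1]^{-\sigma/2}\|w_\mu\|_Z\le\e_1,
\end{equation}
where $\e_1$ is a large multiple of $\e$. It implies
\begin{equation}\label{envelope}
\mu^{1/2}\|w_\mu\|_{U^p}+\|w_\mu\|_Z\lesssim\e_\mu:=\e_1[\mu:1]^{\sigma/2}.
\end{equation}
Section \ref{secbil} proves a bilinear estimate that suffices for all quadratic interactions except the low-high ones. Section \ref{secg} treats $g$ and the higher order terms in \eqref{eqw}. The $Z$ norm is estimated in Section \ref{secZ}, and the low-high interactions in Section \ref{seclh}. Both theorems are proved in Section \ref{secend}. The linear tools, which do not involve the equation, are collected in the Appendix.

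\section{Bilinear estimates}\label{secbil}

In this section $b$ and $c$ have frequencies $\la_1$ and $\la_2$, and $\mu,\la,\theta,\beta$ are as in \eqref{angles}.

\begin{pro}\label{crude}
We have
\[
\|P_{\la_0}\cI T(b,c)\|_{V^{3/2}}\lesssim\mu^{1/2}(\la/\mu)^\gamma\|b\|_{U^p}\|c\|_{U^p}.
\]
For the commutator in Lemma \ref{model} there is an additional factor $\mu/\la$.
\end{pro}

\subsection{Level sets}
There is a function $b^*$ with $|\hat b(t,\xi)|\le b^*(\xi)$ for all $t$ and $\|b^*\|_2\lesssim\|b\|_{U^p}$. For an atom, take the square function of the $\hat f_n$. Order the frequencies by decreasing values of $b^*$. Let $E_h$ be the set of those whose rank, in measure, lies between $h^2\la^3$ and $4h^2\la^3$, and let $b^h$ be the Fourier restriction of $b$ to $E_h$. By \eqref{ortho} there are numbers $\mathsf b_h$ such that
\[
\sum_h\mathsf b_h^2\lesssim\|b\|_{U^p}^2,\qquad\|b^h\|_{U^p}\le\mathsf b_h,\qquad b^*\le\frac{\mathsf b_h}{h\la^{3/2}}\quad\text{on }E_h .
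\]
Define $c^h$ and $\mathsf c_h$ likewise.

\begin{lem}
Let $\Xi=[h:\theta][h':\theta]$. Then
\begin{align}
\|T^d(b^h,c^{h'})\|_{L^\infty L^2}&\lesssim d\,\mu^{1/2}(\la/\mu)^{1/4}\,\Xi^{1/12}\,\mathsf b_h\mathsf c_{h'},\label{Linf}\\
\|T^d(b,c)\|_{L^{4/3}L^2}&\lesssim d^{1/4}\mu^{1/2}(\la/\mu)^{1/4}\|b\|_{U^p}\|c\|_{U^p},\label{L43}\\
\|T^d(b^h,c^{h'})\|_{L^2L^2}&\lesssim d^{1/2}\mu^{1/2}(\la/\mu)^{1/4}\,\Xi^{1/36}\,\mathsf b_h\mathsf c_{h'}.\label{L2}
\end{align}
The bound \eqref{Linf} also holds for the transposes of $T^d$, and after modulation projections are applied to the inputs.
\end{lem}

\begin{proof}
The smaller plate of each pair has volume $\sim\mu^3\theta^2$. Lemma \ref{model} and Bernstein's inequality therefore give
\begin{equation}\label{fixed}
\|T^d(f,f')\|_2\lesssim d\mu^{1/2}\|f\|_2\|f'\|_2 .
\end{equation}
On the other hand, the symbol is $O(\theta)$, and all three directions lie in a cap of radius $O(\theta)$. The integral of $b^*1_{E_h}$ over the frequencies with direction in such a cap is $O(\la^{3/2}\min(h,\theta^2/h)\,\mathsf b_h)$. By Young's inequality and orthogonality of the caps,
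\[
\|T^d(b^h,c^{h'})\|_{L^\infty L^2}\lesssim\theta^2\la^{3/2}[h:\theta]\,\mathsf b_h\mathsf c_{h'}=d\mu^{1/2}(\la/\mu)^{3/2}[h:\theta]\,\mathsf b_h\mathsf c_{h'} .
\]
The same holds with $h'$ in place of $h$. The geometric mean of these three bounds, with weights $\frac56,\frac1{12},\frac1{12}$, is \eqref{Linf}. The argument applies equally to the transposes. Modulation projections preserve the majorants up to a constant.

To get \eqref{L43}, apply \eqref{Candy} to each pair of plates, multiply by $\beta$, and sum using \eqref{ortho}. Interpolation between \eqref{Linf} and \eqref{L43} gives \eqref{L2}.
\end{proof}

The next lemma performs the summation over angles.

\begin{lem}\label{sum}
Let $F_d(b,c)\ge0$ be functions of $t$, countably subadditive in $b$ and in $c$. Suppose that, for some $\varrho_1<1$,
\[
\|F_d(b^h,c^{h'})\|_{L^{\varrho_1}}\le\mathsf A\,d^{1-1/\varrho_1}\mathsf b_h\mathsf c_{h'},\qquad
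\|F_d(b^h,c^{h'})\|_{L^\infty}\le\mathsf B\,d\,\Xi^{1/24}\mathsf b_h\mathsf c_{h'} .
\]
Then $\sum_d\|F_d(b,c)\|_{L^1}\lesssim\mathsf A^{\varrho_1}\mathsf B^{1-\varrho_1}\|b\|_{U^p}\|c\|_{U^p}$.
\end{lem}

\begin{proof}
Use $\|F\|_1\le\|F\|_{\varrho_1}^{\varrho_1}\|F\|_\infty^{1-\varrho_1}$. The powers of $d$ cancel. The sums over $h$ and $h'$ are convolutions of $\ell^2$ sequences with a summable one, and we conclude by Cauchy--Schwarz in $d$.
\end{proof}

\subsection{Proof of Proposition \ref{crude}}
We pair $T^d(b,c)$ with a function $\psi$ of frequency $\la_0$, bounded in $U^3$ and supported in $[0,t_*]$. The time integral vanishes if all three functions have modulation less than $d/8$. So it suffices to treat three terms, in each of which one function carries $Q_{\ge d/8}$ and each of the others carries $Q_{<d/8}$ or nothing. Let $F_d$ be the modulus of the spatial pairing. By \eqref{Linf}, we may take $\mathsf B\sim\mu^{1/2}(\la/\mu)^{1/4}$ in Lemma \ref{sum}.

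Suppose that $\psi$ has high modulation. Then \eqref{modul} in $L^3_t$ and \eqref{L43} give the first hypothesis of the lemma, with $1/\varrho_1=\frac13+\frac34$ and $\mathsf A\sim\mathsf B$.

Suppose that $b$ has high modulation; the case of $c$ is identical. By Lemma \ref{model},
\[
F_d\lesssim\beta\,\|Q_{\ge d/8}b(t)\|_2\Big(\sum_\Pi\|\tilde P_{\la_1}(B_\Pi c\cdot\bar\psi)(t)\|_2^2\Big)^{1/2}.
\]
The last factor is $O((\la\mu)^{1/2}\|c\|_{U^p})$ in $L^2_t$. This follows from the $L^4$ case of \eqref{Str} and from \eqref{ortho}, where we first decompose $c$ and $\psi$ into cubes of side $\mu$ if $\la_1\sim\mu$. Since $\beta\lesssim(d/\mu)^{1/2}$, \eqref{modul} gives the hypothesis with $\varrho_1=\varrho$ and $\mathsf A\sim\mu^{1/2}(\la/\mu)^{1/2}$. The resulting power of $\la/\mu$ is $\varrho/2+\delta/4=\gamma$. \qed

\section{Estimates on $g$ and on the cubic terms}\label{secg}

\subsection{Estimates on $g$}

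\begin{pro}\label{prog}
Let $b,c$ have frequencies $\la_1\le\la_2$, and let $\mu=\min(\la_0,\la_1)$. For any $K$ disjoint intervals $I_j$ and test waves $v_j$,
\begin{align}
\|P_{\la_0}T_a(b,c)\|_\cG&\lesssim\mu^{1/2}(\la_1/\la_2)^{1/6}\|b\|_Y\|c\|_Y,\label{g1}\\
\sum_j\int_{I_j}\int|P_{\la_0}T_a(b,c)|\,|v_j|^2&\lesssim\mu\Lg K\,\|b\|_Y\|c\|_Y .\label{g2}
\end{align}
\end{pro}

\begin{proof}
We use \eqref{product}, which provides a factor $1/\la_2$. Bernstein's inequality bounds the $L^\infty L^2$ norm by $\mu^{3/2}/\la_2$. Placing $b$ in $L^3L^6$ and $c$ in $L^6L^3$ bounds the $L^2L^2$ norm by $(\la_1/\la_2)^{2/3}$. Since $\la_0\la_1/\la_2\sim\mu$, this gives \eqref{g1}.

For \eqref{g2} we use Cauchy--Schwarz and Lemma \ref{steps}, after decomposing into cubes of side $\la_0$ if $\la_0\ll\la_2$. The product contributes $\mu\la_2\Lg K$ in both cases.
\end{proof}

\subsection{Estimates on the cubic terms}

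\begin{pro}\label{cubic}
Let $b_1,b_2,b_3$ have frequencies $\nu_1,\nu_2,\nu_3$ with $\nu_1\le\nu_2$. Let $n_1\le n_2\le n_3$ be the same numbers in increasing order. For $\mathfrak m\in\cB_0$, let $\mathcal C_\mu$ be either
\[
T_{\mathfrak m}(P_\mu T_a(b_1,b_2),b_3)\qquad\text{or}\qquad T_a(P_\mu T_{\mathfrak m}(b_1,b_2),b_3).
\]
Then
\begin{equation}\label{cubicbound}
\sum_\mu\|\mathcal C_\mu\|_{L^1L^{2,1}}\lesssim(n_1n_2)^{1/2}\Big(\frac{n_3}{n_1}\Big)^{4\eta}\Big(\frac{n_2}{n_3}\Big)^{1/2}\prod_i\|b_i\|_Y,
\end{equation}
with one exception. For the first expression with $\nu_3\gg\nu_2$, the factor $(n_2/n_3)^{1/2}$ must be omitted.
\end{pro}

\begin{proof}
We apply \eqref{Str} with time exponent $(\frac12-\eta)^{-1}$ to two of the factors, and with time exponent $(2\eta)^{-1}$ to the remaining one. By H\"older's inequality the product lies in $L^1L^{2,1}$. If $\nu_1\sim\nu_2$, we first decompose $b_1$ and $b_2$ into cubes of side $\mu$. Otherwise $\mu\sim\nu_2$. The symbol $a$ provides the factor $1/\nu_2$ in the first expression and $1/\max(\mu,\nu_3)$ in the second.

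If $\nu_3\ge\nu_2$, take $b_3$ as the remaining factor. After summing over $\mu$, the product is $O((n_1n_2)^{1-2\eta}n_3^{4\eta})$. It is multiplied by $1/n_2$ or by $1/n_3$, and the claim follows in both cases.

If $\nu_3<\nu_2$, take $b_2$ as the remaining factor. For $\nu_1\ll\nu_2$ we get the same bound with the factor $1/n_3$. For $\nu_1\sim\nu_2$ we get
\[
\sum_\mu\frac{(\mu\nu_2)^{1/2+\eta}\nu_3^{1-2\eta}}{\max(\mu,\nu_3)}\lesssim\nu_2^{1/2+\eta}\nu_3^{1/2-\eta}.
\]
This suffices, because $n_1\sim\nu_3$ and $n_2\sim n_3$.
\end{proof}

\section{Estimates in the $Z$ norm}\label{secZ}

\begin{pro}\label{proZ}
For $F$ supported in $[0,t_*]$,
\begin{equation}\label{Z1}
\|P_\mu\cI F\|_Z\lesssim\mu^{1/2}\|P_\mu F\|_{L^1L^{2,1}} .
\end{equation}
Let $b,c$ have frequencies $\nu\le\nu'$, with $c$ supported in $[0,t_*]$. Put $\ell=\min(\nu,\mu)$ and $\Gamma=\nu'/\ell$. Then
\begin{equation}\label{Z2}
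\|P_\mu\cI T(b,c)\|_Z\lesssim\Gamma^{2\delta}\mu^{1/2}\big(\ell^{1/2}\|b\|_{U^p}+1_{\nu\ll\mu}\|b\|_Z\big)\|c\|_{U^p}.
\end{equation}
\end{pro}

We first record a pointwise consequence of the definition of $Z$.

\begin{lem}\label{point}
Let $b$ have frequency $\nu$. For $D\le C_0\nu$, define $x_D$ by
\[
(D/\nu)^{1/2}\Big\|\sup_\kappa\|Q_DP_\kappa b(t)\|_{L^\infty_x}\Big\|_{L^{1/(1-2\eta)}_t}=D^{2\eta}x_D .
\]
Then $\sum_Dx_D\lesssim\|b\|_Z$.
\end{lem}

\begin{proof}
Let $\alpha=(D/\nu)^{1/2}$. The function $Q_DP_\kappa b$ has space-time Fourier support in a box with sides $D,\nu,\nu\alpha,\nu\alpha$. Its value at a point is therefore controlled by a rapidly convergent sum of the averages of its modulus over translates of a small multiple of the dual box. On each such translate there is a test wave of frequency $\nu$, a wave packet, with $|v|^2\gtrsim\nu^3\alpha^2$.

Divide $\R$ into intervals $J$ of length $1/D$, and put $x_{D,J}=\alpha D^{-1}\sup_{t\in J,\,\kappa}\|Q_DP_\kappa b(t)\|_\infty$. By the above, any $K$ of these numbers have sum $O(z_D(b;K,\nu))$. Consequently
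\[
x_D\le\|x_{D,J}\|_{\ell^{1/(1-2\eta)}_J}\lesssim\sum_{K\text{ dyadic}}K^{-2\eta}z_D(b;K,\nu).
\]
Now sum over $D$ and use \eqref{Znorm}.
\end{proof}

\subsection{Reduction to weighted integrals}
Fix $K$ and $\la\ge\mu$. For each $d$, fix intervals, caps and test waves as in the definition of $z_d$. If $F$ has frequency $\mu$, then
\[
Q_dP_\kappa\cI F(t)=d^{-1}\int\zeta(t')\,e^{it'\iota\Lambda/d}P_\kappa\tilde P_\mu F(t-t'/d)\,dt'
\]
for a Schwartz function $\zeta$. The kernel of $e^{it'\iota\Lambda/d}P_\kappa\tilde P_\mu$ is $O(\jp{t'}^C)$ in $L^1$ and $O(\mu^3\theta^2)$ in $L^\infty$. We move its modulus onto $|v_j|^2$ and use $\theta/d=1/(\mu\theta)$. Up to a rapidly convergent integral in $t'$ and a translation of the intervals, $z_d(\cI F;K,\la)$ is then bounded by
\begin{equation}\label{weighted}
\frac1{\mu\theta}\sum_j\int_{I_j}\int|F_j|\,\rho_j\,dx\,dt .
\end{equation}
Here $\rho_j\lesssim\mu^3\theta^2$ is an average of densities $|v|^2$ of test waves of frequency at most $\la$. The function $F_j$ may be any one with $Q_dP_{\kappa_j}F_j=Q_dP_{\kappa_j}F$. The weight $\rho=\sum_j1_{I_j}\rho_j$ satisfies
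\begin{equation}\label{rho}
\|\rho\|_{L^\infty L^1}\le1,\qquad\|\rho\|_{L^\infty}\lesssim\mu^3\theta^2,\qquad\|\rho\|_{L^2L^2}\lesssim K^{1/2}\la,
\end{equation}
the last by the $L^4$ Strichartz estimate.

We can now prove \eqref{Z1}. Let $F^{**}(t,n)$ be the largest average of $|F(t)|$ over a set of measure $n$. By \eqref{rho}, $\int|F|\rho\,dx\lesssim F^{**}(t,n)$ with $n=(\mu^3\theta^2)^{-1}$. Since $1/(\mu\theta)=(\mu n)^{1/2}$ and $\sum_nn^{1/2}F^{**}(t,n)\lesssim\|F(t)\|_{L^{2,1}}$, the bound follows.

For \eqref{Z2} we write $P_\mu T=\sum_DT^D$ and fix the ratio $D/d=2^k$. The angles attached to $T^D$ by \eqref{angles} are
\[
\alpha=(D/\ell)^{1/2}\quad\text{and}\quad\beta=\big(D\mu/(\nu\nu')\big)^{1/2}.
\]
Thus $\alpha$ and $\Gamma$ now play the roles that $\theta$ and $\la/\mu$ had in Section \ref{secbil}. Lemma \ref{steps} gives
\begin{equation}\label{bcrho}
\sum_\Pi\iint|A_\Pi b|^2\rho\lesssim\nu\ell\Lg K\,\|b\|_{U^p}^2,\qquad
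\sum_\Pi\iint|B_\Pi c|^2\rho\lesssim\nu'\mu\Lg K\,\|c\|_{U^p}^2 .
\end{equation}

\subsection{The case $k\le6$}
Let $L_1=C\Lg(K\Gamma2^{|k|}\la/\mu)$ with $C$ large. Let $b'$ be the sum of the $b^h$ with $|\log_2(h/\alpha)|\le L_1$, and define $c'$ likewise. Both depend on $d$, and by \eqref{ortho}
\begin{equation}\label{window}
\sum_d\|b'\|_{U^p}^2\lesssim L_1\|b\|_{U^p}^2,\qquad\sum_d\|c'\|_{U^p}^2\lesssim L_1\|c\|_{U^p}^2 .
\end{equation}
By \eqref{L2} and \eqref{rho}, the contribution of $T^D(b^h,c^{h'})$ to \eqref{weighted} is at most a constant times
\[
2^{k/2}(\ell\mu)^{1/2}\,\Gamma^{1/4}K^{1/2}(\la/\mu)\,\big([h:\alpha][h':\alpha]\big)^{1/36}\mathsf b_h\mathsf c_{h'} .
\]
By the choice of $L_1$, the difference $T^D(b,c)-T^D(b',c')$ therefore contributes $O(2^{k/2}(\ell\mu)^{1/2}\|b\|_{U^p}\|c\|_{U^p})$ to the sum over $d$.

In $T^D(b',c')$, at most $(2+\Gamma2^{|k|})^C$ pairs $\Pi$ contribute to a given cap $\kappa_j$. We keep only these in $F_j$. Fix $j$, such a pair, and a test wave $v$. The caps of $\Pi_1$ and $\Pi_2$ are at distance $\sim\beta$. So we can split $v=v'+v''$, where the directions of $v'$ stay at distance $\gtrsim\beta$ from $\Pi_1$, and those of $v''$ stay at distance $\gtrsim\beta$ from $\Pi_2$. With norms in $L^2(I_j\times\R^3)$,
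\[
\int_{I_j}\int|A_\Pi b'||B_\Pi c'||v|^2\le2\|A_\Pi b'\,v'\|\,\|B_\Pi c'\,v'\|+2\|A_\Pi b'\,v''\|\,\|B_\Pi c'\,v''\| .
\]
Take the worst $v$ for each $(d,j,\Pi)$, and apply Cauchy--Schwarz in these three indices.

In the first product, the first factor is summed by Lemma \ref{whitney}, with the projection $b\mapsto b'$ absorbed into $A_\Pi$. The second factor is summed by Lemma \ref{steps} and \eqref{window}. In the second product the roles of $b$ and $c$ are exchanged. Since
\[
\frac\beta{\mu\theta}(\nu\ell)^{1/2}(\nu'\mu)^{1/2}=2^{k/2}(\ell\mu)^{1/2},
\]
the $\ell^1_d$ norm of \eqref{weighted} is at most a constant times
\[
2^{k/2}(\ell\mu)^{1/2}\Lg^{3/2}(K\Gamma2^{|k|})\,L_1^{1/2}\,\|b\|_{U^p}\|c\|_{U^p}.
\]
For the $\ell^2_d$ norm, run the same argument with $b'=b$ and $c'=c$, and bound the second factor uniformly in $d$. The result is the same, without $L_1^{1/2}$. Both bounds sum over $k\le6$ and are consistent with \eqref{Znorm} and \eqref{Z2}.

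\subsection{The case $k\ge7$}
Now the output has modulation much smaller than $D$. We may therefore replace $T^D(b,c)$ by
\begin{equation}\label{two}
T^D(b,Q_{\ge D/16}c)+T^D(\tilde Q_Db,Q_{<D/16}c),\qquad\tilde Q_D=\sum_{D/8\le D'\le8D}Q_{D'} .
\end{equation}
We bound the $\ell^1_d$ norm uniformly in $\la$, which covers both terms in \eqref{Znorm}. We apply Lemma \ref{sum}, with index $D$, to $F_D(t)=(\mu\theta)^{-1}\int|\,\cdot\,|\,\rho\,dx$, where the dot stands for either term of \eqref{two}.

There are two bounds for $F_D(b^h,c^{h'})/(\mathsf b_h\mathsf c_{h'})$ in $L^\infty$. From \eqref{Linf} and $\|\rho\|_{L^\infty L^2}\lesssim\mu^{3/2}\theta$, we get $D(\ell\mu)^{1/2}\Gamma^{1/4}\Xi^{1/12}$. From Lemma \ref{model} and $\rho\lesssim\mu^3\theta^2$, we get
\[
\beta\mu^2\theta\lesssim D(\ell\mu)^{1/2}\,\Gamma\,2^{-k/2}.
\]
Their geometric mean allows us to take $\mathsf B\sim(\ell\mu)^{1/2}\Gamma2^{-k/4}$.

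For the first term of \eqref{two},
\[
F_D\lesssim\frac\beta{\mu\theta}\|Q_{\ge D/16}c(t)\|_2\Big(\sum_\Pi\|A_\Pi b(t)\,\rho(t)\|_2^2\Big)^{1/2}.
\]
By \eqref{modul}, \eqref{rho} and \eqref{bcrho}, this has $L^\varrho$ norm at most a constant times
\[
\beta\mu^{1/2}D^{-1/p}(\nu\ell)^{1/2}\Lg K\,\|b\|_{U^p}\|c\|_{U^p}.
\]
So we can take $\mathsf A\sim(\ell\mu)^{1/2}\Lg K$. Lemma \ref{sum} bounds the sum over $d$ by
\begin{equation}\label{chigh}
(\ell\mu)^{1/2}\,\Gamma^\delta\,2^{-k\delta/4}\Lg K\,\|b\|_{U^p}\|c\|_{U^p},
\end{equation}
which is summable in $k$.

For the second term we exchange the roles of $b$ and $c$. This multiplies $\mathsf A$ by $\mu/(\nu\ell)^{1/2}$, which is harmless unless $\nu\ll\mu$. In that case we obtain only \eqref{chigh} with $\Gamma$ in place of $\Gamma^\delta$, and we need a second bound.

So let $\nu\ll\mu$. Then $\beta\sim\alpha\gtrsim\theta$, and only $O(1)$ pairs $\Pi$ contribute to each cap $\kappa_j$. Writing $c$ for $Q_{<D/16}c$, we bound \eqref{weighted} by
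\[
\int\beta\sup_\Pi\|A_\Pi\tilde Q_Db(t)\|_\infty\,H(t)\,dt,\qquad
H=\frac1{\mu\theta}\Big(\sum_\Pi\Big(\int|B_\Pi c|\,\rho\,dx\Big)^2\Big)^{1/2}.
\]
By \eqref{rho} and \eqref{bcrho},
\[
\|H\|_{L^\infty}\lesssim\mu^{1/2}\|c\|_{U^p},\qquad\|H\|_{L^2}\lesssim\mu^{1/2}d^{-1/2}\Lg K\,\|c\|_{U^p}.
\]
Hence $\|H\|_{L^{1/(2\eta)}}\lesssim\mu^{1/2}d^{-2\eta}\Lg K\,\|c\|_{U^p}$. H\"older's inequality and Lemma \ref{point} now bound the sum over $d$ by
\[
2^{2\eta k}\mu^{1/2}\Lg K\,\|b\|_Z\|c\|_{U^p}.
\]
Take the geometric mean of this bound, with weight $1-\delta$, and the previous one, with weight $\delta$. The frequency loss becomes $\Gamma^\delta$. The power of $2^k$ is at most $2\eta-\delta^2/4<0$, so we can sum in $k$. This proves \eqref{Z2}. \qed

\section{The low-high interactions}\label{seclh}

\begin{pro}\label{para}
Assume \eqref{boot} with $\e_1$ small, and let $\la>1$. Let $y\in C^1([0,t_*];L^2)$ have frequency $\la$ and solve
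\[
\cL y=2T(u_{\ll\la},y)+G .
\]
Put $M=\|y(0)\|_2+\|\cI G\|_{V^{3/2}}$. Then
\[
\|y\|_{V^r}\lesssim\min(\la,\jp{t_*})^{C\e_1}M,\qquad\|y\|_{U^p}\lesssim\la^{\sigma/8}M .
\]
\end{pro}

Throughout this section, $L=\Lg\min(\la,t_*)$, and $I_1,\dots,I_K$ are arbitrary disjoint subintervals of $[0,t_*]$.

\subsection{Splitting of the operator}
On profiles, the map $2T(u_{\ll\la},\cdot)$ acts as $\bV^g+\sum_d\bV_d$. Here $\bV^g$ is the contribution of $g_{\ll\la}$, and $\bV_d=\sum_{\mu\le c_*\la}\bV_{\mu,d}$, with
\[
\bV_{\mu,d}(t)f=2e^{-it\iota\Lambda}T^d\big(w_\mu(t),e^{it\iota\Lambda}\tilde P_\la f\big).
\]
These operators on $L^2$ are norm continuous in $t\in[0,t_*]$, and the sums converge in norm by \eqref{fixed}.

The sets $\Pi_1+\Pi_2$ have bounded overlap. Since $c_*$ is small, their directions are at distance $\sim\theta$ from those of $\Pi_1$, as are the directions of $\Pi_2$. Lemma \ref{model} therefore gives, for $\|f\|_2\le1$,
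\begin{equation}\label{Vf}
\|\bV_{\mu,d}(t)f\|_2^2\lesssim\theta^2\sum_\Pi f_\Pi^2\,\|A_\Pi w_\mu(t)\,v_\Pi(t)\|_2^2,\qquad\sum_\Pi f_\Pi^2\lesssim1 .
\end{equation}
Here the $f_\Pi$ are numbers independent of $t$, and the $v_\Pi$ are test waves with directions at distance $\sim\theta$ from $\Pi_1$. The adjoint of $\bV_{\mu,d}$ satisfies the same bound.

Let $\chi_1$ be a Schwartz function with integral $1$ and Fourier support in $[-\frac18,\frac18]$. Let $\chi_2(t)=1_{t>0}-\int_{-\infty}^t\chi_1$, which decays rapidly. Define
\[
\bR_d(t)=\int\chi_1(t')\bV_d(t-t'/d)\,dt',\qquad\bN_d(t)=\frac1d\int\chi_2(t')\bV_d(t-t'/d)\,dt' .
\]
Then $\bV_d=\bN_d'+\bR_d$, where the prime denotes $\partial_t$. Put
\[
\bN'=\sum_d\bN_d',\qquad\bR=\bV^g+\sum_d\bR_d .
\]

\subsection{Estimate of $\bR$}
We claim that
\begin{equation}\label{Rbound}
\sum_j\Big\|\int_{I_j}\bR\,dt\Big\|\lesssim\e_1K^\eta L^{1/2}.
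\end{equation}
For $\bV^g$ this follows from \eqref{product} and \eqref{g2}, since $\sum_{\nu\le\nu'}\nu\jp\nu^{-s_0}\jp{\nu'}^{-s_0}<\infty$.

The phase of $\bV_{\mu,d}$ has size between $d/2$ and $2d$, while the convolution with $\chi_1$ retains only time frequencies below $d/8$. So in $\bR_d$ we may replace $w_\mu$ by $\tilde Q_dw_\mu$. Pair with two unit vectors, apply Lemma \ref{model}, and sum over $\Pi$ by Cauchy--Schwarz. We find that $(\mu,d)$ contributes at most a constant times $\sum_{d'\sim d}z_{d'}(w_\mu;K,\la)$ to \eqref{Rbound}. By \eqref{Znorm} and \eqref{envelope}, the sum over $d$ is $O(\e_\mu K^\eta\Lg^{1/2}(\la/\mu))$.

Alternatively, the $\ell^2$ part of \eqref{Znorm} bounds the terms with $d\ge1/t_*$ by $O(\e_\mu K^\eta\Lg^{1/2}(\mu t_*))$. By \eqref{fixed}, those with $d<1/t_*$ contribute $O(\e_\mu)$. Taking the better of the two bounds and summing over $\mu$ gives \eqref{Rbound}.

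\subsection{Estimates of $\bN_d$}
Let $\bM_d$ stand for $\bN_d$, for $d^{-1}\bN_d'$, or for one of their adjoints. In each case $d\bM_d(t)$ is the integral of $\bV_d(t-t'/d)$, or of its adjoint, against a fixed finite measure in $t'$. For an interval $I$ define
\begin{align*}
S(I)&=\max_\bM\sup_{\|f\|_2\le1}\sum_d\min(1,d|I|)\sup_{t\in I}\|\bM_d(t)f\|_2,\\
\Omega(I)^2&=\max_\bM\sum_d\sup_{\|f\|_2\le1}d\int_I\|\bM_d(t)f\|_2^2\,dt .
\end{align*}

\begin{lem}\label{SO}
$\displaystyle\sum_j\big(S(I_j)+\Omega(I_j)\big)\lesssim\e_1K^{1/2}\big(L^{1/2}+\Lg^2K\big)$.
\end{lem}

\begin{proof}
By Minkowski's inequality we may fix $\mu$ and $t'$. We then have to estimate $d^{-1}\bV_{\mu,d}$, or its adjoint, on the intervals $I_{j,d}=I_j-t'/d$. For each $d$ these are disjoint.

Since $\theta^2/d=1/\mu$, \eqref{Vf} and Lemma \ref{whitney} show that the contribution to $\sum_j\Omega(I_j)^2$ is $O(\e_\mu^2\Lg^2K)$. By Cauchy--Schwarz in $j$, this is acceptable.

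For $S$, fix unit vectors $f_j$, and let $n_{j,d}$ be as in Lemma \ref{bessel} with $b=w_\mu$. Let $f_{j,d}$ be the sum of the level set pieces $f_j^h$ with $|\log_2(h/\theta)|\le C\Lg(K\la/\mu)$. By \eqref{Linf}, if $C$ is large,
\[
\sum_dd^{-1}\sup_t\|\bV_{\mu,d}(t)(f_j-f_{j,d})\|_2\lesssim\e_\mu/K .
\]
If $t_*<\la$, we take instead $f_{j,d}=f_j$. In both cases
\[
\|f_{j,d}\|_2\le1,\qquad\sum_{1/t_*\le d\lesssim\mu}\|f_{j,d}\|_2^2\lesssim L\Lg(\mu+\mu^{-1})+\Lg K .
\]
By \eqref{Vf}, we have $d^{-1}\|\bV_{\mu,d}(t)f_{j,d}\|_2\lesssim n_{j,d}\|f_{j,d}\|_2$ for $t\in I_{j,d}$.

For the pairs $(j,d)$ with $d|I_j|\ge K^2$, Cauchy--Schwarz and \eqref{bessel1} give the bound
\[
\e_\mu K^{1/2}\big(L\Lg(\mu+\mu^{-1})+\Lg K\big)^{1/2}.
\]
Over the remaining pairs, the weights $\min(1,d|I_j|)$ have sum $O(K\Lg K)$. So Cauchy--Schwarz and \eqref{bessel2} give $\e_\mu K^{1/2}\Lg^{3/2}K$. Both bounds can be summed over $\mu$.
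\end{proof}

\subsection{The first two iterated integrals}
For $I=[t_1,t_2]$ let
\[
\bA(I)=\int_I\bN'(t)\,dt,\qquad\bB(I)=\int_I\bN'(t)\bA([t_1,t])\,dt .
\]
We show that
\begin{equation}\label{AB}
\|\bA(I)\|+\|\bB(I)\|^{1/2}\lesssim S(I)+\Omega(I).
\end{equation}
Split $\bN'=\bN_{lo}'+\bN_{hi}'$ according to whether $d|I|<1$ or $d|I|\ge1$. The sum $\bN_{hi}$ is finite. For unit vectors $f$ and $t\in I$ we have
\[
\int_I\|\bN_{lo}'f\|_2\,dt\le S(I),\qquad\sum_{d|I|\ge1}\|\bN_d(t)f\|_2\le S(I),
\]
and likewise for the adjoints. Hence $\|\bA([t_1,t])\|\le3S(I)$ for all $t\in I$.

It follows that the part of $\bB$ with outer factor $\bN_{lo}'$ is $O(S(I)^2)$. After an integration by parts, so is the part with outer factor $\bN_{hi}'$ and inner factor $\int_{t_1}^t\bN_{lo}'-\bN_{hi}(t_1)$. What remains is
\[
\sum_{d_1,d_2\ge1/|I|}\int_I\bN_{d_2}'\bN_{d_1}\,dt .
\]
We pair this with two unit vectors. Let $\Omega_d^2$ be the $d$-th summand of $\Omega(I)^2$, summed over the four choices of $\bM$. If $d_2\le d_1$, Cauchy--Schwarz in space-time bounds the term by $(d_2/d_1)^{1/2}\Omega_{d_1}\Omega_{d_2}$. If $d_2>d_1$, we integrate by parts. The boundary terms have sum at most $2S(I)^2$, and the new integral is at most $(d_1/d_2)^{1/2}\Omega_{d_1}\Omega_{d_2}$. Schur's test now gives \eqref{AB}.

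\subsection{Partition of time}
Let $Y_0(I)$ and $\varpi(J)$ be the quantities associated with $\bN'$ in Lemma \ref{rough}. Let
\[
\varpi_1(J)=\sup\sum_j\Big\|\int_{I_j}\bR\,dt\Big\|^{3/2},
\]
the supremum being over partitions of $J$. Both $\varpi$ and $\varpi_1$ are continuous and superadditive.

By Lemma \ref{SO} and \eqref{AB}, in any disjoint family of intervals the $K$-th largest value of $Y_0$ is $O(\e_1K^{-1/2}(L^{1/2}+\Lg^2K))$. Since $r>2$, it follows that
\begin{equation}\label{count}
\sum_j\min(1,Y_0(I_j))^r\lesssim\e_1^2L+\e_1^r .
\end{equation}
In the same way, \eqref{Rbound} and $\eta<1/3$ give $\varpi_1([0,t_*])\lesssim(\e_1L^{1/2})^{3/2}\lesssim\e_1L$.

Let $c_0$ be a small constant, independent of $\e_1$. Starting from $t=0$, cut $[0,t_*]$ into consecutive intervals $J$ with $\varpi(J)+\varpi_1(J)=c_0$, the last one possibly having a smaller value. On their subintervals we have $Y_0\le1$. So by \eqref{count} and the bound on $\varpi_1$, their number is $O(1+\e_1L)$.

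Let $J=[t_1,t_2]$ be one of these intervals, and let $\bU(t)$ be the propagator of $\bN'$ from $t_1$ to $t$. By Lemma \ref{rough}, $\bU$ and $\bU^{-1}$ are bounded and have $r$-variation $O(1)$ on $J$. Denote profiles by $\flat$. Then
\[
y^\flat(t)=\bU(t)\Big(y^\flat(t_1)+\int_{t_1}^t\bU^{-1}\big(\bR y^\flat+G^\flat\big)\,dt'\Big).
\]
Since $\frac1r+\frac23>1$, two applications of Young's inequality \eqref{young} give
\[
\|y\|_{V^r(J)}\lesssim\|y(t_1)\|_2+c_0^{2/3}\|y\|_{V^r(J)}+\|\cI G\|_{V^{3/2}} .
\]
The middle term can be absorbed. Iterating over the intervals, we get $\|y\|_{V^r}\lesssim e^{C\e_1L}M$. This is the first bound of the proposition.

\subsection{Recovering the $U^p$ norm}
Because $\gamma<1/2$, we have $\sum_{\mu\le\la}\mu^{1/2}(\la/\mu)^\gamma\jp\mu^{-s_0}\lesssim\la^{1/2}$. Proposition \ref{crude} for $w_{\ll\la}$ and Proposition \ref{cubic} for $g_{\ll\la}$ therefore give
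\[
\|y\|_{V^{3/2}}\lesssim M+\la^{1/2}\|y\|_{U^p}.
\]
By H\"older's inequality,
\[
\|y\|_{U^p}\lesssim\|y\|_{V^{p_0}}\lesssim\big(M+\la^{1/2}\|y\|_{U^p}\big)^\vartheta\big(\la^{C\e_1}M\big)^{1-\vartheta}.
\]
The left side is finite, so $\|y\|_{U^p}\lesssim\la^{\vartheta+C\e_1}M\le\la^{\sigma/8}M$. \qed

\section{Conclusion of the proofs}\label{secend}

Time reversal preserves our class of systems, so we consider only $t\ge0$. The symbols are bounded, so
\[
\|T_q(u,u')\|_{H^m}\lesssim\|\hat u\|_1\|u'\|_{H^m}+\|u\|_{H^m}\|\hat u'\|_1 .
\]
This gives local existence and uniqueness for $m>3/2$. It also shows that an $H^\infty$ solution can be continued as long as its $H^2$ norm stays bounded.

For such a solution, the left side of \eqref{boot} is continuous in $t_*$. For the $Z$ norm this follows from \eqref{Z1}, since $\cL w$ consists of products of $H^\infty$ functions. The left side is $O(\e)$ as $t_*\to0$. Moreover, the fixed time bound in the proof of \eqref{g1} gives $\|w(0)\|_{H^m}\lesssim_m\|u^0\|_{H^m}$.

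\subsection{Closing the bootstrap}
For $\la>1$, equation \eqref{eqw} reads $\cL w_\la=2T(u_{\ll\la},w_\la)+G_\la$, where
\begin{align*}
G_\la={}&2[P_\la,T(u_{\ll\la},\cdot)]w+P_\la T(w-w_{\ll\la},w-w_{\ll\la})\\
&+P_\la\big(2T(g-g_{\ll\la},w)+T(g,g)-2T_a(T_q(u,u),u)\big).
\end{align*}
We claim that, for $m\ge0$,
\begin{equation}\label{source}
\|\cI P_{\le1}\cL w\|_{V^{3/2}}+\sup_{\la>1}\la^{m+\sigma/2}\|\cI G_\la\|_{V^{3/2}}+\sup_\la\jp\la^{m+\sigma/2}\|g_\la\|_\cG\lesssim_m\e_1\|u\|_m .
\end{equation}
In each term we measure the factor of highest frequency by $\|u\|_m$, and the other factors by \eqref{boot}.

By Proposition \ref{crude}, the quadratic terms in $G_\la$ contribute $\e_1\|u\|_m$ times
\[
\sum_{\mu\le\la}\mu^{1/2}\Big(\frac\mu\la\Big)^{1-\gamma}\jp\mu^{-s_0}\la^{-m}+\sum_{\nu\gtrsim\la}\la^{1/2}\Big(\frac\nu\la\Big)^\gamma\nu^{-s_0-m}\lesssim\la^{-m-\sigma}.
\]
At an output frequency $\la\le1$ the corresponding sums are $O(\la^{1/2-\gamma})$, which is summable.

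In the remaining terms we substitute $g=T_a(u,u)$. In $T(g,g)$ we do this for the factor of higher frequency. The exceptional case of Proposition \ref{cubic} then occurs in $G_\la$ only inside the commutator, which supplies an extra factor $\mu/\la\lesssim n_2/n_3$. For $P_{\le1}\cL w$ it occurs only with $n_3\lesssim1$, where it is harmless. Now
\[
\sum_{n_1\le n_2\le n_3}n_1^{1/2-4\eta}\jp{n_1}^{-s_0}\,n_2\jp{n_2}^{-s_0}\,n_3^{-1/2+4\eta}\lesssim n_3^{-\sigma+4\eta}\qquad(n_3\ge1\text{ fixed}),
\]
and the same sum is $O(n_3^{1/2})$ for $n_3\le1$. Summing over $n_3\gtrsim\la$ gives the claim for these terms. The bound for $g$ follows from \eqref{g1}, because $\sigma<1/6$. It also shows that $\|g_\la\|_\cG\lesssim\la^{1/4}\e_1\|u\|_0$ for $\la\le1$. This proves \eqref{source}.

Proposition \ref{para} and \eqref{source} give
\begin{equation}\label{iterate}
\|u\|_{m+\sigma/4}\lesssim_m\|u^0\|_{H^{m+\sigma/2}}+\e_1\|u\|_m .
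\end{equation}
Taking $m=s_0-\sigma/4$, we get $\|u\|_{s_0}\lesssim\e+\e_1^2$.

For the $Z$ norm, we apply \eqref{Z2} to $T(w,w)$. To the other terms of \eqref{eqw}, including the exceptional one, we apply \eqref{Z1} and Proposition \ref{cubic}. This yields
\[
\|w_\mu\|_Z\lesssim\e_1\sum_{\nu\lesssim\mu}\Big(\frac\mu\nu\Big)^{2\delta}\e_\nu\frac{\mu^{1/2}}{\jp\mu^{s_0}}
+\e_1^2\sum_{\nu\gtrsim\mu}\Big(\frac\nu\mu\Big)^{2\delta}\frac\mu{\jp\nu^{2s_0}}
+\e_1^3\frac{\mu^{1/2}}{\jp\mu^{s_0-4\eta}}\lesssim\e_1\e_\mu .
\]
Thus \eqref{boot} improves, provided that $\e_1$ is a large multiple of $\e$ and $\e$ is small. By continuity it holds throughout the time of existence.

Using \eqref{iterate} once more, we obtain $\|u\|_m\lesssim_m\|u^0\|_{H^{m+\sigma/4}}$. For $m=s_0$ this follows by absorbing the last term, and for larger $m$ by induction. No further smallness is required. Hence smooth solutions are global. Finally, \eqref{source} and the first bound of Proposition \ref{para} give, for $m\ge s$ and $\la>1$,
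\begin{equation}\label{final}
\|u_\la\|_{L^\infty([0,t_*];L^2)}\lesssim_m\min(\la,\jp{t_*})^{C\e}\big(\|u^0_\la\|_2+\la^{-m-\sigma/4}\|u^0\|_{H^m}\big).
\end{equation}
Together with the low frequency bounds, this proves \eqref{mainbound} for smooth solutions.

\subsection{Differences, rough data and scattering}
Let $u,u'$ be two smooth solutions with small data, and denote differences by a dot. Then
\[
\cL\dot w_\la=2T(u_{\ll\la},\dot w_\la)+2T(\dot u_{\ll\la},w'_\la)+\dot G_\la .
\]
Each term of $\dot G_\la$, $\dot g$ and $P_{\le1}\cL\dot w$ contains one difference, which we measure by $\|\dot u\|_0$. The worst case is when it has the highest frequency, because $\jp\nu^{-s_0}$ is decreasing. So the proof of \eqref{source} with $m=0$ applies.

The new term $T(\dot u_{\ll\la},w_\la')$ also obeys that bound. By Proposition \ref{crude}, $\dot w_{\ll\la}$ contributes $\e_1\|\dot u\|_0$ times
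\[
\sum_{\mu\le\la}\mu^{1/2}(\la/\mu)^\gamma\la^{-s_0}\lesssim\la^{-\sigma}.
\]
By Proposition \ref{cubic}, $\dot g_{\ll\la}$ contributes $O(\e_1^2\la^{-\sigma+4\eta}\|\dot u\|_0)$. As in \eqref{iterate}, we get $\|\dot u\|_{\sigma/4}\lesssim\|\dot u^0\|_{H^{\sigma/2}}+\e_1\|\dot u\|_0$. Therefore
\begin{equation}\label{lip}
\|u-u'\|_{L^\infty L^2}\lesssim\|\dot u^0\|_{H^s}.
\end{equation}

Given $u^0\in H^m$, consider the solutions with data $P_{\le n}u^0$. By \eqref{lip} they converge in $L^\infty L^2$. By \eqref{final} they also converge in $L^\infty([0,\infty);H^{m-C\e})$ and in $C([0,t_*];H^m)$. The limit solves \eqref{W}, because $T_q$ maps $L^2\times L^2$ to $H^{-2}$. It inherits \eqref{final} and \eqref{lip}, and these imply the continuity statements.

Scattering is preserved under uniform limits, so it suffices to prove it for smooth solutions. The profiles of $P_{\le1}w$ and $w_\la$ have finite $p$-variation on $[0,\infty)$. Hence they converge as $t\to\infty$. Each $g_\la$ belongs to $L^2L^2$ and has time derivative in $L^\infty L^2$, so $\|g_\la(t)\|_2\to0$. The uniform bounds above allow us to sum over $\la$ in every $H^m$. This completes the proof of Theorem \ref{main}. \qed

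\subsection{Proof of Theorem \ref{sharp}}\label{secsharp}
Take the data $(f,f',0)$. Then $u_1$ and $u_2$ are free, and
\[
e^{-it|\xi_0|}\hat u_3(t,\xi_0)=\int\frac{e^{it\phi}-1}{i\phi}\,q\,\hat f(\xi_1)\hat f'(\xi_2)\,d\xi_1 .
\]
Write $\xi=(\xi^\perp,\xi^3)$ with $\xi^\perp=(\xi^1,\xi^2)$. Let $\hat f(\xi)=1/|\xi^\perp|$ on the set
\[
1\le\xi^3\le2,\qquad C/\la\le|\xi^\perp|\le1,\qquad\xi^1\ge|\xi^\perp|/2,
\]
and $\hat f=0$ elsewhere. Let $\hat f'$ be the indicator function of the ball $B(\la e_3,10)$. Then $\|f\|_{H^s}\|f'\|_{H^s}\sim\la^s(\log\la)^{1/2}$.

If $C$ is large, then on these supports $q\sim|\xi_1^\perp|$ and $\phi\sim|\xi_1^\perp|^2$, both being positive. Hence $\int q\phi^{-1}\hat f\hat f'\,d\xi_1\sim\log\la$ for $\xi_0\in B(\la e_3,1)$. The term containing $e^{it\phi}$ tends to $0$ as $t\to\infty$ by the Riemann--Lebesgue lemma, since $\nabla_{\xi_1}\phi\ne0$. So for large $t$,
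\[
\|u_3(t)\|_{H^s}\gtrsim(\log\la)^{1/2}\|f\|_{H^s}\|f'\|_{H^s}.
\]
Thus the bounded bilinear maps $(f,f')\mapsto P_{\le n}u_3(t)\in H^s$, with $n\ge1$ and $t\ge0$, are not uniformly bounded. By the Banach--Steinhaus theorem, they are unbounded at a residual set of pairs $(f,f')\in H^s\times H^s$. This set is invariant under multiplication by small constants, which proves the first statement.

The symmetry $u\mapsto nu(nt,nx)$ divides the time by $n$. It multiplies the ratio of $\|u_3\|_{H^s}$ to $\|f\|_{H^s}\|f'\|_{H^s}$ by $\sim n^{1/2-s}$. So if $s\le1/2$, the same argument applies with $t$ restricted to $[0,1/k]$. We conclude by intersecting the residual sets over $k\in\mathbb N$. \qed

\appendix
\section{Tools from harmonic analysis}

\subsection{Known estimates}
Let $P_{\mathfrak c}$ denote smooth projections to cubes of side $\ell\lesssim\la$ within $\{|\xi|\sim\la\}$. By \cite{KlT}, the kernel of $e^{it\Lambda}P_{\mathfrak c}$ is $O(\la\ell/|t|)$. Real interpolation and the $TT^*$ argument, as in \cite{KT}, then give
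\begin{equation}\label{Str}
\Big\|\Big(\sum_{\mathfrak c}\|P_{\mathfrak c}u\|_{L^{p_2,2}_x}^2\Big)^{1/2}\Big\|_{L^{p_1}_t}\lesssim(\la\ell)^{1/p_1}\|u\|_{U^{p_1}},\qquad\frac1{p_1}+\frac1{p_2}=\frac12,\quad2<p_1<\infty .
\end{equation}
One proves this first for free waves, and then transfers it to atoms. It also holds with $\|u\|_\cG$ on the right, by Bernstein's inequality and $\|u\|_{L^{p_1}L^2}\le\la^{-1/p_1}\|u\|_\cG$. Hence it holds for $u\in Y$.

Next, let $b,c$ have frequencies $\la_1\le\la_2$. Suppose that their directions lie in two caps at distance $\sim\beta$, with radii a small multiple of $\beta$. Then
\begin{equation}\label{Candy}
\|bc\|_{L^{4/3}L^2}\lesssim\beta^{-1/2}\la_1^{3/4}(\la_2/\la_1)^{1/4}\|b\|_{U^2}\|c\|_{U^2}.
\end{equation}
This is \cite[Theorem 1.2 and Corollary 1.6]{C} with exponents $(4/3,2)$, applied to the cone after the usual parabolic rescaling. Waves of opposite signs are reduced to waves of equal signs by conjugating one factor.

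Finally, we recall Young's inequality \cite{Y}. If $1/p_1+1/p_2>1$, then for an operator-valued path $X$ and a vector-valued path $X_1$, or the reverse,
\begin{equation}\label{young}
\Big\|\int X\,dX_1\Big\|_{p_2\text{-var}}\lesssim\big(\sup\|X\|+\|X\|_{p_1\text{-var}}\big)\|X_1\|_{p_2\text{-var}} .
\end{equation}

\subsection{Bilinear estimates against test waves}
In the next two lemmas, $b$ has frequency $\nu$. An \emph{admissible family} is a family of uniformly bounded Fourier multipliers $A_\Pi$, with boundedly overlapping supports, each contained in a cube of side $O(\ell)$, where $\ell\lesssim\nu$.

\begin{lem}\label{steps}
Let $(A_\Pi)$ be admissible. For each $\Pi$, take at most $K$ disjoint intervals $I$ and test waves $v_{\Pi,I}$. Then
\[
\sum_{\Pi,I}\|A_\Pi b\cdot v_{\Pi,I}\|_{L^2(I\times\R^3)}^2\lesssim\nu\ell\Lg K\,\|b\|_Y^2 .
\]
\end{lem}

\begin{proof}
For $b\in\cG$, use $\|A_\Pi b\|_{L^2L^\infty}\lesssim\ell^{3/2}\|A_\Pi b\|_{L^2L^2}$. For $b\in U^2$, the atomic structure and orthogonality reduce matters to one free wave $b$ supported in a cube.

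First let $K=1$, and let $v$ have frequency $\nu_1$. By Plancherel's theorem and Cauchy--Schwarz, $\|bv\|_{L^2}^2/\|b(0)\|_2^2$ is controlled by
\begin{equation}\label{delta}
\sup_{\tau,\xi_0}\int\delta_0\big(\tau-\iota|\xi|-\iota'|\xi_0-\xi|\big)\,d\xi,
\end{equation}
where $\xi$ and $\xi_0-\xi$ are restricted to the Fourier supports. We may assume that $|\xi_0|\gtrsim\max(\nu,\nu_1)$. Indeed, if $\nu\sim\nu_1$, we split into $O(1)$ sectors and conjugate $v$ where necessary. In the coordinates $\varsigma=|\xi|$, $\varsigma'=|\xi_0-\xi|$ and the angle around $\xi_0$, the volume element is $\varsigma\varsigma'/|\xi_0|$. Since $\varsigma$ lies in an interval of length $O(\ell)$, \eqref{delta} is $O(\nu\ell)$.

For general $K$, let $\bT f=\sum_I1_Iv_I\,e^{it\iota\Lambda}P_{\mathfrak c}f$. Divide the intervals into an earlier half and a later half, with corresponding operators $\bT_1$ and $\bT_2$. At fixed times $t,t'$, the spatial kernel of $\bT_1\bT_2^*$ has Hilbert--Schmidt norm $O(\nu\ell/|t-t'|)$. This follows from the dispersive bound and the normalization of the test waves. The two halves lie on opposite sides of a point, so Hilbert's inequality gives $\|\bT_1\bT_2^*\|\lesssim\nu\ell$. Therefore
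\[
\|\bT\|^2\le\max(\|\bT_1\|^2,\|\bT_2\|^2)+C\nu\ell,
\]
and the lemma follows by induction.
\end{proof}

\begin{lem}\label{whitney}
Let $\beta\lesssim1$ run over a geometric sequence. For each $\beta$, let $(A_\Pi)$ be an admissible family such that the directions of each support lie in a cap of radius $O(\beta)$. For each $\beta$, take at most $n$ pairs $(\Pi,I)$, the intervals being disjoint for fixed $\Pi$. For each pair, take a test wave $v_{\Pi,I}$ with directions at distance $\gtrsim\beta$ from those of $A_\Pi$. Then
\[
\sum_\beta\sum_{(\Pi,I)}\|A_\Pi b\cdot v_{\Pi,I}\|_{L^2(I\times\R^3)}^2\lesssim\nu\ell\Lg^2(n\nu/\ell)\,\|b\|_{U^2}^2 .
\]
\end{lem}

\begin{proof}
We may assume that $b$ is free. Suppose first that its directions lie in a cap of radius $\beta'\ll\beta$, at distance $\gtrsim\beta$ from those of a test wave $v$. We claim that
\begin{equation}\label{transv}
\|bv\|_{L^2}\lesssim\nu(\beta'/\beta)^{1/2}\|b(0)\|_2 .
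\end{equation}
For each dyadic $\beta''\gtrsim\beta$, split the part of $v$ at distance $\sim\beta''$ into $O(1)$ narrow caps. For each piece, the argument of $\delta_0$ in \eqref{delta} has derivative $\gtrsim\beta''$ along a fixed unit vector. Every planar projection of the Fourier support of $b$ has area $O(\nu^2\beta')$. So \eqref{delta} is $O(\nu^2\beta'/\beta'')$, and \eqref{transv} follows by summing over $\beta''$.

Let $\bT_\beta$ map $b(0)$ to the family $(1_IA_\Pi b\cdot v_{\Pi,I})$ belonging to $\beta$. By Lemma \ref{steps}, $\|\bT_\beta\|^2\lesssim\nu\ell\Lg n$. Each component of $\bT_{\beta'}^*$ has norm $O(\nu)$, and its range is localized to a cap of radius $O(\beta')$. Thus \eqref{transv} gives $\|\bT_\beta\bT_{\beta'}^*\|\lesssim n\nu^2[\beta:\beta']^{1/2}$. Apply Schur's test to the matrix $(\bT_\beta\bT_{\beta'}^*)$, using the smaller of the two bounds for each entry.
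\end{proof}

\subsection{A Bessel inequality}

\begin{lem}\label{bessel}
Let $b$ have frequency $\mu$. For each $d\lesssim\mu$, let $I_{1,d},\dots,I_{K,d}$ be disjoint intervals. With $\theta=(d/\mu)^{1/2}$ and caps $\kappa$ of radius $\sim\theta$, put
\[
n_{j,d}=\frac1{\mu\theta}\sup_{t\in I_{j,d}}\sup_\kappa\|P_\kappa b(t)\|_\infty,\qquad m_{j,d}=\min(1,d|I_{j,d}|).
\]
Then
\begin{align}
\sum_{d|I_{j,d}|\ge K^2}n_{j,d}^2&\lesssim\mu\|b\|_{U^2}^2,\label{bessel1}\\
\sum_{j,d}m_{j,d}\,n_{j,d}^2&\lesssim\mu\Lg^2K\,\|b\|_{U^2}^2 .\label{bessel2}
\end{align}
\end{lem}

\begin{proof}
For an atom, $n_{j,d}^2$ is at most the sum of the corresponding quantities for its free waves. So we may assume that $b$ is free. Choose times $t_{j,d}\in I_{j,d}$, caps and points that nearly attain the suprema. Then $n_{j,d}\lesssim\mu^{1/2}|\jp{b(0),e_{j,d}}|$ for certain wave packets $e_{j,d}$. By the volume of the Fourier supports and the dispersive estimate,
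\[
|\jp{e_{j,d},e_{k,d'}}|\lesssim[d:d']^{1/2}\jp{d_-(t_{j,d}-t_{k,d'})}^{-1},\qquad d_-=\min(d,d').
\]
It suffices to bound the norm of this Gram matrix.

For \eqref{bessel1}, fix $(j,d)$ and $d'$. The intervals $I_{k,d'}$ under consideration have length at least $K^2/d'$. So all but $O(1)$ of them satisfy $|t_{j,d}-t_{k,d'}|\ge K^2/d'$. The row sum is therefore at most a constant times
\[
\sum_{d'}[d:d']^{1/2}\Big(1+K\min\Big(1,\frac{d'}{K^2d_-}\Big)\Big)\lesssim1 .
\]

For \eqref{bessel2}, consider an interval of length $\Delta\ge1/d'$. The points $t_{k,d'}$ lying in it carry a total weight $\sum m_{k,d'}\lesssim\min(K,d'\Delta)$. Hence, for every $t$,
\[
\sum_km_{k,d'}\jp{d_-(t-t_{k,d'})}^{-1}\lesssim(d'/d_-)\Lg K .
\]
By Schur's test, the $(d,d')$ block of the Gram matrix of the vectors $m_{j,d}^{1/2}e_{j,d}$ has norm at most a constant times
\[
[d:d']^{1/2}\,\frac{(dd')^{1/2}}{d_-}\,\Lg K=\Lg K .
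\]
It also has norm $O(K[d:d']^{1/2})$. The smaller of these two bounds has sum $O(\Lg^2K)$ over $d'$.
\end{proof}

\subsection{Linear equations with rough coefficients}
The last lemma is the linear case of a standard estimate for rough paths \cite{L}. We include the argument of Davie \cite{D}, because our hypotheses involve only products of operators.

\begin{lem}\label{rough}
Let $2<r<3$, and let $\bM(t)$ be a norm continuous family of operators on a Hilbert space, for $t$ in a compact interval $J$. For $I=[t_1,t_2]\subset J$, let $\bU(I)$ be the propagator of $\partial_ty=\bM y$ from $t_1$ to $t_2$. Put
\begin{gather*}
\bA(I)=\int_I\bM\,dt,\qquad\bB(I)=\int_I\bM(t)\bA([t_1,t])\,dt,\\
Y_0(I)=\max\big(\|\bA(I)\|,(2\|\bB(I)\|)^{1/2}\big),\qquad\varpi(I)=\sup\sum_jY_0(I_j)^r,
\end{gather*}
the supremum being over partitions of $I$. Then $\varpi$ is superadditive and continuous. If $\varpi(J)$ is below a constant depending only on $r$, then $\|\bU(I)-1\|\lesssim_r\varpi(I)^{1/r}$ for all $I\subset J$.
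\end{lem}

\begin{proof}
Let $I$ be the union of consecutive intervals $I_1$ and $I_2$. Then
\[
\bA(I)=\bA(I_1)+\bA(I_2),\qquad\bB(I)=\bB(I_1)+\bB(I_2)+\bA(I_2)\bA(I_1).
\]
So $Y_0$ is subadditive. Since $Y_0(I)\le|I|\sup\|\bM\|$, Minkowski's inequality shows that $\varpi^{1/r}$ is Lipschitz in the endpoints.

Let $\bG=1+\bA+\bB$ and $\bE=\bU-\bG$. For small $\varkappa>0$, let $\bar\varpi(I)=\varpi(I)+\varkappa|I|$. Because $\|\bE(I)\|=O(|I|^3)$, the number $\Theta=\sup_I\|\bE(I)\|\bar\varpi(I)^{-3/r}$ is finite. The identities above give
\[
\bE(I)=\bE(I_2)\bU(I_1)+\bG(I_2)\bE(I_1)+O(\bar\varpi(I)^{3/r}).
\]
We can choose the dividing point so that $\bar\varpi(I_1),\bar\varpi(I_2)\le\frac12\bar\varpi(I)$.

Fix $c_1$ with $1<c_1<2^{3/r-1}$, and suppose that $\|\bU\|,\|\bG\|\le c_1$ on all subintervals of $J$. Then $\Theta\le2^{1-3/r}c_1\Theta+C$, and so $\Theta\lesssim1$. Letting $\varkappa\to0$, we obtain $\|\bU(I)-1\|\lesssim\varpi(I)^{1/r}$. When $\varpi(J)$ is small, this improves the supposition. A continuity argument in the length of $J$ completes the proof.
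\end{proof}

\begin{thebibliography}{99}

\bibitem{C} T. Candy, Multi-scale bilinear restriction estimates for general phases, \emph{Math. Ann.} 375 (2019); arXiv:1707.08944.

\bibitem{CH} T. Candy and S. Herr, On the division problem for the wave maps equation, \emph{Ann. PDE} 4 (2018).

\bibitem{CLL} T. Cass, C. Litterer and T. Lyons, Integrability and tail estimates for Gaussian rough differential equations, \emph{Ann. Probab.} 41 (2013).

\bibitem{Ch} D. Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, \emph{Comm. Pure Appl. Math.} 39 (1986).

\bibitem{D} A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, \emph{Appl. Math. Res. Express} (2008).

\bibitem{GLY} M. Gao, J. Li and H. Yin, Long time smooth solutions of 3D cubic quasilinear wave systems with small weakly decaying initial data, arXiv:2604.17683.

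\bibitem{GY} M. Gao and H. Yin, Global classical solutions to 3D irrotational compressible Euler equations of Chaplygin gases with weakly decaying initial data, arXiv:2608.13166.

\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, Global solutions for 3D quadratic Schr\"odinger equations, \emph{Int. Math. Res. Not.} (2009).

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem{HY} K. Hidano and K. Yokoyama, Global existence for null-form wave equations with data in a Sobolev space of lower regularity and weight, arXiv:1909.04969.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).

\bibitem{K} S. Klainerman, The null condition and global existence to nonlinear wave equations, \emph{Lectures in Appl. Math.} 23 (1986).

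\bibitem{KM} S. Klainerman and M. Machedon, Estimates for null forms and the spaces $H_{s,\delta}$, \emph{Int. Math. Res. Not.} (1996).

\bibitem{KlT} S. Klainerman and D. Tataru, On the optimal local regularity for Yang--Mills equations in $\R^{4+1}$, \emph{J. Amer. Math. Soc.} 12 (1999).

\bibitem{KoT} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, \emph{Comm. Pure Appl. Math.} 58 (2005).

\bibitem{KST} J. Krieger, J. Sterbenz and D. Tataru, Global well-posedness for the Maxwell--Klein--Gordon equation in $4+1$ dimensions: small energy, \emph{Duke Math. J.} 164 (2015).

\bibitem{L} T. Lyons, Differential equations driven by rough signals, \emph{Rev. Mat. Iberoamericana} 14 (1998).

\bibitem{MS} S. Montgomery-Smith, Time decay for the bounded mean oscillation of solutions of the Schr\"odinger and wave equations, \emph{Duke Math. J.} 91 (1998).

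\bibitem{MVV} A. Moyua, A. Vargas and L. Vega, Restriction theorems and maximal operators related to oscillatory integrals in $\R^3$, \emph{Duke Math. J.} 96 (1999).

\bibitem{PS} F. Pusateri and J. Shatah, Space-time resonances and the null condition for first-order systems of wave equations, \emph{Comm. Pure Appl. Math.} 66 (2013); arXiv:1109.5662.

\bibitem{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem{S1} J. Sterbenz, Global regularity for general non-linear wave equations I. $(6+1)$ and higher dimensions, \emph{Comm. Partial Differential Equations} 29 (2004).

\bibitem{S2} J. Sterbenz, Global regularity and scattering for general non-linear wave equations II. $(4+1)$ dimensional Yang--Mills equations in the Lorentz gauge, \emph{Amer. J. Math.} 129 (2007).

\bibitem{Tao} T. Tao, Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates, \emph{Math. Z.} 238 (2001).

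\bibitem{Ta} D. Tataru, On global existence and scattering for the wave maps equation, \emph{Amer. J. Math.} 123 (2001).

\bibitem{Wo} T. Wolff, A sharp bilinear cone restriction estimate, \emph{Ann. of Math.} 153 (2001).

\bibitem{Y} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, \emph{Acta Math.} 67 (1936).

\bibitem{ZZ} Z. Zhang and Y. Zhou, Non-time-decaying global classical solutions to nonlinear wave equations in 3D under the null condition, arXiv:2608.29500.

\end{thebibliography}

\end{document}
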